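\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\F}{\mathcal F}
\newcommand{\Z}{\mathcal Z}
\newcommand{\E}{\mathcal E}
\newcommand{\rr}{\mathfrak r}
\newcommand{\rd}[2]{\langle #1\rangle_{#2}}

\begin{document}

\title[Sharp Nikodym maximal bounds in curved spaces]{Sharp bounds for Nikodym maximal functions in 3-dimensional curved spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponents $p$ for which the Nikodym maximal operator over a family of geodesics in a Riemannian three-manifold has $L^p$ norm $O(\delta^{-\varepsilon})$. We assume that the off-diagonal Ricci curvature vanishes to finite order along the geodesics. If the largest order of vanishing is $m$, the answer is $p\ge m+4$. Under Sogge's chaotic curvature condition, therefore, the Euclidean $L^3$ estimate is replaced by an $L^5$ estimate, and this is optimal. The proof uses the Wang--Zahl theorem and the Euclidean Kakeya maximal estimate in dimension $m+4$.
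\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth Riemannian manifold of dimension three, and let $\F$ be a compact family of geodesic segments whose common length is less than the injectivity radius. If $T^\delta_\gamma$ is the $\delta$-neighborhood of $\gamma$, the Nikodym maximal function is
$$f^*_\delta(x)=\sup_{x\in\gamma\in\F}|T^\delta_\gamma|^{-1}\int_{T^\delta_\gamma}|f|,$$
with $\sup\emptyset=0$. In $\mathbb R^3$ the optimal estimate says that this operator has norm $O(\delta^{-\varepsilon})$ on $L^3$. In this paper we find and prove the estimate which takes its place in curved space.

Some hypothesis is needed. For constant curvature the problem reduces to the Euclidean one \cite{GaLX}, but Minicozzi and Sogge \cite{MS} constructed smooth metrics with Nikodym-type sets of dimension two. Sogge \cite{S} introduced the chaotic curvature condition to exclude such examples. He showed that it forces Minkowski dimension at least $7/3$, and he left open the problem of optimal bounds for $f^*_\delta$. His condition is the case $m=1$ of the following one.

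\begin{definition}\label{order}
The family $\F$ has order at most $m$ if, for every $\gamma\in\F$ and every parallel orthonormal pair $E,N$ normal to $\gamma$, the function $s\mapsto\Ric(E(s),N(s))$ has no zero of order greater than $m$.
\end{definition}

At any point of $\gamma$ one can rotate the pair so that $\Ric(E,N)=0$, so $m\ge1$. Dai, Gong, Guo and Zhang \cite{DGGZ} related chaotic curvature to a contact order condition on the distance function. For that case Guo, Liu and Xi \cite{GuLX} obtained Hausdorff dimension $15/7$. Dai, Gong and Guo \cite{DGG} showed that for a generic analytic metric all geodesics have order at most $3$, and deduced the dimension bound $2+1/11$. For an open class of translation invariant families of curves, Nadjimzadah \cite{N1} reached dimension $2.348$. One obstacle to going further is that geodesics do not organize into surfaces as lines do (see \cite{GGNSZ}).

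Our main result is the following.

\begin{theorem}\label{main}
If $\F$ has order at most $m$, then for every $\varepsilon>0$
\begin{equation}\label{mainest}
\|f^*_\delta\|_{L^p(M)}\le C_\varepsilon\delta^{-\varepsilon}\|f\|_{L^p(M)},\qquad p\ge m+4,\quad 0<\delta<1 .
\end{equation}
Suppose also that $\F$ contains all geodesics near some $\gamma$ along which $\Ric(E,N)$ has an interior zero of order exactly $m$. Then \eqref{mainest} fails for every $p<m+4$.
\end{theorem}

Thus under the chaotic curvature condition the critical space is $L^5$. For the generic metrics of \cite{DGG}, \eqref{mainest} holds on $L^7$ with no restriction on the directions of the geodesics. We also get the optimal form of the dimension bounds in \cite{S}.

\begin{corollary}\label{dim}
Let $\F$ have finite order and let $\Omega\subset M$. Suppose that the set of points lying on some $\gamma\in\F$ with $|\gamma\cap\Omega|>0$ has positive measure. Then $\Omega$ has Hausdorff dimension $3$.
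\end{corollary}

We use two Euclidean theorems. In both, $T$ denotes a tube of length $1$ and radius $\epsilon$, and $Y(T)$ is a subset of $T$.

\begin{theorem}[Wang and Zahl \cite{WZ}; see \cite{GWZ}]\label{WZthm}
For every $\beta>0$ there is an $\eta>0$ such that the following holds for small $\epsilon$. Suppose that each convex set $U\subset\mathbb R^3$ contains at most $D|U|\epsilon^{-2}$ tubes from a finite family, and that $\sum|Y(T)|\ge\epsilon^\eta\sum|T|$. Then $|\bigcup Y(T)|\ge\epsilon^\beta D^{-1}\sum|T|$.
\end{theorem}

This is Theorem 1.1 of \cite{GWZ}, applied to a random subfamily as in Section 3 of that paper. Repeated tubes are allowed.

\begin{theorem}[Kakeya maximal estimate]\label{Kthm}
If tubes in $\mathbb R^n$ have $\epsilon$-separated directions and $|Y(T)|\ge\nu|T|$, then $|\bigcup Y(T)|\ge c_{n,\beta}\,\epsilon^\beta\nu^n\sum|T|$ for every $\beta>0$.
\end{theorem}

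This follows in the standard way \cite{B,T} from the local smoothing theorem in the recent preprint \cite{O}; see \cite{Wa} for an exposition. We need it only for $n=m+4$, and only in Section 5. Corollary \ref{dim} does not depend on it.

Let us describe the argument. High multiplicity means that many geodesics lie in a very short box. We lengthen such boxes step by step and keep track of the density of the geodesics in them. The use of boxes of maximal density comes from \cite{WZ,GWZ}. If the geodesics look straight in a box, Theorem \ref{WZthm} gives a longer box of the same density. The difficulty is that boxes can become so thin that curvature matters. In a thin box the geodesics look like cubic polynomials, and the box has a slope which depends on time in a rough way, so the known projection theorems do not apply. Our main new ingredient is a projection estimate which allows such a slope. It shows that the thin regime can occur only at a negligible proportion of the scales.

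Section 2 contains the geometry of these boxes, and Section 3 the projection estimate. In Section 4 we lengthen boxes without loss when each geodesic meets them for a dense set of times. In Section 5 we treat general sets of times and obtain \eqref{mainest}. Section 6 gives the counterexamples and lists what is left open.

\section{Planks in Fermi normal coordinates}

Put $k=m+3$. By compactness it suffices to treat geodesics near a fixed one. These are graphs over a time variable $t$. We may extend them slightly, since Definition \ref{order} is an open condition. We bound $f^*_\delta$ on each slice $t=t_0$. One may replace $|f|$ by its averages over $\delta$-cubes, and logarithms are harmless. So \eqref{mainest} follows from the next restricted weak-type inequality and the trivial $L^\infty$ bound.

\begin{proposition}\label{discrete}
Let $\Z\subset\F$ consist of geodesics crossing $t=t_0$ at $\delta$-separated points. Suppose that each passes within $O(\delta)$ of at least $\lambda/\delta$ members of a set $\E$ of $\delta$-cubes. Then
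$$\#\E\ge c_\varepsilon\,\delta^{\varepsilon}\lambda^{k+1}\delta^{-1}\#\Z .$$
\end{proposition}

Fix a small $\varepsilon_0>0$. At the cost of a factor $\delta^{O(\varepsilon_0)}$ we may assume that the members of $\Z$ are within $\delta^{\varepsilon_0}$ of one another in $C^1$. Constants $C$ may depend on $g$, $\F$ and $\varepsilon_0$.

We argue along a sequence $\delta\to0$ on which all objects depend, and take limits along a fixed ultrafilter. We write $A\la B$ if $A\le\delta^{-o(1)}B$, and $A\approx B$ if $A\la B\la A$. We write $A\ll B$ if $A\le\delta^cB$ for some $c>0$. These bounds are uniform over the families under discussion. Scales and time intervals are dyadic. The symbol $\rd{x}{a}$ denotes $x$ rounded to a multiple of $a$.

A \emph{refinement} of a finite set is a subset containing a proportion $\ga1$ of it. A \emph{variable} is a function on such a set with polynomially many values. We always refine so that each tuple of variables under consideration takes all its values with $\approx$ equal frequency. This is done by dyadic pigeonholing, and by a diagonal argument if there are countably many variables. Let $N(X)$ be the number of values of $X$, and put $N(X\mid Y)=N(X,Y)/N(Y)$. Up to $\approx$ these are exponentials of Shannon entropies. They therefore obey the chain rule and decrease under conditioning. They are unchanged by further refinement. We say that $Y$ \emph{determines} $X$ if $N(X\mid Y)\approx1$.

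We now define our boxes. Take $\gamma\in\Z$, a time interval $I$ of length $\ell$, a parallel frame $E,N$ normal to $\gamma$, and numbers $w,h$ with
\begin{equation}\label{dims}
\delta\la h\la w\la\delta^{\varepsilon_0}\ell,\qquad \ell\le\delta^{\varepsilon_0}.
\end{equation}
Let $(s,x_1,x_2)$ be the corresponding Fermi coordinates, with $s=0$ at the start of $I$. The \emph{normalized coordinates} are
$$\tau=s/\ell,\qquad y=x_1/w,\qquad z=x_2/h .$$
The \emph{plank} with center $\gamma$ and dimensions $(\ell,w,h)$ is the set of geodesics satisfying $|y|,|z|\la1$ over $I$. We call $h/w$ its \emph{aspect}. Containment of planks is always understood up to a dilation by $\delta^{-o(1)}$. Two planks are \emph{equivalent} if each contains the other. Each operation below raises this dilation to a bounded power. When we refine to enforce an upper bound, we do so for a dilation exceeding all such powers.

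We shall work in regions where the normalized coordinates and velocities are at most $L$. Here $L$ is so small a power of $1/\delta$ that errors $O(\delta^{\varepsilon_0}L^C)$ are much less than every normalized scale in use. We call such errors \emph{negligible}.

In Fermi coordinates the Christoffel symbols vanish on $\gamma$. Also $\Gamma^2_{11}=0$ when $x_2=0$, since the $x_1$-lines there are geodesics. After rescaling, all the symbols and their derivatives are therefore negligible, with two exceptions:
\begin{equation}\label{chr}
\Gamma^z_{\tau\tau}=-A(\tau,y),\qquad \Gamma^z_{\tau y}=-B(\tau,y),\qquad A(\tau,0)=B(\tau,0)=0 .
\end{equation}
By Taylor's theorem and \eqref{dims}, we may take $A$ and $B$ to be polynomials of degree at most $C$, again with negligible error. To the same accuracy the geodesic equations are
\begin{equation}\label{geod}
\ddot y=0,\qquad \ddot z=A(\tau,y)+2B(\tau,y)\dot y .
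\end{equation}

Let $(v,e,n)$ be an orthonormal frame with $v$ tangent to such a geodesic and $e$ in the span of $v$ and $\partial_y$. In three dimensions $\langle R(e,v)v,n\rangle=\Ric(e,n)$. The coordinate formula for the curvature tensor then gives, up to sign and negligible error,
\begin{equation}\label{rho}
\rho(\tau,y,\dot y):=A_y-B_\tau+B_y\dot y=\frac{\ell^2w}{h}\Ric(e,n).
\end{equation}
Let $\rr(P)$ be the maximum of $|\rho|$ on the unit cube. Integrating from $y=0$ shows that $\rr(P)$ is comparable to $\|A\|+\|B\|$, where $\|\cdot\|$ is any norm on polynomials of bounded degree. We call $P$ \emph{admissible} if $\rr(P)\la1$. This always holds if $h=w$.

\begin{lemma}\label{planks}
Let $P$ be admissible.

{\rm(a)} Let $Z\in P$ have coordinates $(y_0(\tau),z_0(\tau))$. There is a parallel frame along $Z$ whose normalized Fermi coordinates are $(\tau,y-y_0(\tau),z-z_0(\tau))$, up to an error $\la\|B\|$ and a negligible one. The change of coordinates is bi-Lipschitz with constant $\la1$. The resulting plank centered at $Z$ is admissible and equivalent to $P$.

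{\rm(b)} For $1\le L\le w/h$, the $L$-thickening $h\to Lh$ and the $L$-narrowing $w\to w/L$ are admissible. If $K$ is a small power of $1/\delta$, then $P$ lies in the admissible plank with the same center and frame and dimensions $(K\ell,Kw,\min(K^Ch,Kw))$.

{\rm(c)} Every family of admissible planks with the same interval and dimensions has a subfamily, which we call a net, with two properties. Each member of the family is equivalent to one in the net, and only $\la1$ planks of the net are equivalent to any given plank.

{\rm(d)} We have $h\ga w\ell^{m+2}$.
\end{lemma}

\begin{proof}
At one point of $Z$, take the unit normal $e$ to $Z$ which is tangent to the level surface of $z$, and complete the frame with $n$. Up to negligible errors, $we=\partial_y$ and $hn=\partial_z$. By \eqref{chr}, parallel transport along $Z$ changes only the $z$ component of $we$, and by an amount $\la\|B\|$. Combinations of $we$ and $hn$ have negligible $\tau$ component. So, by \eqref{chr} again, the geodesics leaving $Z$ in these directions are straight in the normalized coordinates. This gives (a), with admissibility following from \eqref{rho}.

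Part (b) follows from \eqref{geod}, \eqref{rho} and the polynomial growth of $A$ and $B$. By (a), a plank near a given one is described by five normalized numbers, namely the initial data of its center and one angle. A maximal separated subfamily then gives (c). Finally, Definition \ref{order}, compactness and Taylor's theorem give $\max_I|\Ric(E,N)|\ge c\ell^m$ along the center. With \eqref{rho} this yields (d).
\end{proof}

The first vector of the frame in (a) is well defined up to an angle $\la h/w$. We call it the \emph{slope} of $P$ along $Z$. Fermi coordinates about the same geodesic differ only by a rotation. So if two planks over the same interval share a geodesic $Z$, and their slopes along $Z$ make an angle $\alpha$, then their common geodesics stay within $\la h/\alpha$ of $Z$. The constants in the lemma depend polynomially on the dilation and on $\rr(P)$.

\section{An auxiliary estimate for cubic polynomials}

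If $A=y$ and $B=0$ in \eqref{geod}, then $z$ is a cubic polynomial $\Pi$ and $y=\Pi''$. A short plank of slope $q$ records the number $\Pi-q\Pi''$. The next result says that if the short planks are sparse, then each of them contains essentially one polynomial.

\begin{proposition}\label{cubic}
For all $\kappa,\beta>0$ there is a $\vartheta>0$ such that the following holds for small $\epsilon$. Let $(\omega,t)$ be uniformly distributed on a finite set, with $t$ in a fixed $\epsilon$-separated subset of $[0,1]$. Suppose that each $\omega$ carries a polynomial $\Pi$ of degree at most three, and each pair carries a number $q=q(\omega,t)$. Assume that $|q|$ and the coefficients of $\Pi$ are bounded by $\epsilon^{-\vartheta}$. Put
$$u=\Pi(t)-q\Pi''(t),\qquad S=(t,\rd q\epsilon,\rd u\epsilon).$$
Assume also that:

{\rm(i)} each $\omega$ occurs with at least $\epsilon^{\vartheta-1}$ values of $t$;

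{\rm(ii)} $|q(\omega,t)-q(\omega,t')|\le\epsilon^{-\vartheta}|t-t'|^2$;

{\rm(iii)} for each pair $(\omega,t)$ and each $L\ge1$, at most $\epsilon^{-\vartheta}L^{1-\kappa}$ of the values $(t,q',u')$ of $S$ satisfy $|\Pi(t)-q'\Pi''(t)-u'|\le L\epsilon$.

Then the conditional entropy of $\rd\Pi\epsilon$ given $S$ is at most $\beta\log(1/\epsilon)$. Here $\rd\Pi\epsilon$ denotes the rounded coefficients of $\Pi$.
\end{proposition}

For $q=0$ this is a form of the restricted projection theorem for the moment curve \cite{GGW}, which has its roots in Wolff's work on circles \cite{W}. Our induction on the order of the derivative was suggested by the proofs of decoupling by efficient congruencing, as in \cite{GLYZ}.

\begin{proof}
If not, there is a sequence of counterexamples with $\epsilon,\vartheta\to0$. We use the conventions of Section 2 with $\epsilon$ in place of $\delta$. We may round $\Pi$ to accuracy $\epsilon^{10}$ and refine so that $N(\rd\Pi\epsilon\mid S)\gg1$. Put
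$$c_1=\Pi'(t)-q\Pi''',\quad c_2=\Pi''(t),\quad c_3=\Pi''',\qquad
D_j(\varrho)=\bigl(\rd{c_i}{\epsilon\varrho^{-i}}\bigr)_{j\le i\le3},$$
and let $D_4$ be constant. We shall show by induction on $j=1,2,3$ that
\begin{equation}\label{ind}
S\text{ and }D_{j+1}(\varrho)\text{ determine }D_j(\varrho),\qquad \epsilon\le\varrho\le1 .
\end{equation}
For $\varrho=1$ these three statements say that $S$ determines $\rd\Pi\epsilon$, which is a contradiction.

Suppose that \eqref{ind} holds for smaller indices but fails for $j$ and $\varrho_0$. Put $D=D_{j+1}(\varrho_0)$ and
$$T(\varrho)=N\bigl(\rd{c_j}{\epsilon\varrho^{-j}}\mid S,D\bigr).$$
Then $T(\epsilon^{1/j})\approx1$ and $T(\varrho_0)\gg1$. The limiting exponent of $T(\varrho)$ is a monotone Lipschitz function of the exponent of $\varrho$. It therefore has a nonzero derivative at some scale $\sigma$ with $\epsilon^{1/j}\ll\sigma\ll\varrho_0$. Fix a small $\gamma>0$. For every sufficiently small positive power $X$ of $1/\epsilon$ we then have
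\begin{equation}\label{incr}
T(\sigma X^{-(1-\gamma)/j})\gg T(\sigma X^{-1/j}).
\end{equation}

Let $J$ be the interval of length $\sigma$ containing $t$, and let $a$ be its left endpoint. By (ii) we can choose, for each $(\omega,J)$, a multiple $q_J$ of $\sigma^2+\epsilon$ with $|q-q_J|\la\sigma^2+\epsilon$ on $J$. Put $\Phi=\Pi-q_J\Pi''$. Then $\Phi''=\Pi''$ and
\begin{equation}\label{shear}
\Phi(t)=u+(q-q_J)c_2,\qquad \Phi'(t)=c_1+(q-q_J)c_3 .
\end{equation}
Given $S$ and $q_J$, an uncertainty $x$ in $c_2$ or $c_3$ causes an uncertainty $\la\sigma^2x+\epsilon$ in these products.

Let the variable $\mathcal C_X$ record $J$, $q_J$, the value of $D$ with $t$ replaced by $a$, and the numbers $\rd{\Phi^{(i)}(a)}{X\epsilon\sigma^{-i}}$ for $0\le i\le j$. It depends only on $(\omega,J)$. Consider two polynomials $\Phi$ with the same value of $\mathcal C_X$. Their $i$-th derivatives differ on $J$ by $\la X\epsilon\sigma^{-i}$ if $i\le j$, and by $\la\epsilon\sigma^{-i}$ if $i>j$. Hence \eqref{shear} and (iii) give
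\begin{equation}\label{upper}
n(X):=N(S\mid\mathcal C_X,t)\la X^{1-\kappa}.
\end{equation}
We shall contradict this bound.

Put $\varrho=\sigma X^{-1/j}$ and $X'=X^{1-1/j}$, and let
$$W=\rd{\Phi^{(j-1)}(t)}{X'\epsilon\sigma^{1-j}},\qquad V=\rd{\Phi^{(j)}(t)}{X^{1-\gamma}\epsilon\sigma^{-j}} .$$
By the induction hypothesis, $S$ and $D_j(\varrho)$ determine $D_1(\varrho)$. Together with \eqref{shear}, this has two consequences. First, $(S,\mathcal C_X)$ and $(S,D,\rd{c_j}{\epsilon\varrho^{-j}})$ determine each other. This is because $\epsilon\varrho^{-i}\le X\epsilon\sigma^{-i}$ for $i\le j$, with equality for $i=j$. Second, they determine $W$, because $X'\epsilon\sigma^{1-j}=\epsilon\varrho^{1-j}$.

Now $(\mathcal C_{X'},t)$ determines both $W$ and $\mathcal C_X$. So the chain rule yields
\begin{equation}\label{chain}
n(X)\ga N(W\mid\mathcal C_X,t)\,n(X').
\end{equation}
The same two facts and \eqref{incr} give
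\begin{equation}\label{twoends}
N(V\mid W,\mathcal C_X,t)\ga N(V\mid S,\mathcal C_X)\gg1 .
\end{equation}

To bound the first factor in \eqref{chain}, let $U=(J,q_J,\Pi)$. By (i) we have $N(t\mid U)\approx\sigma/\epsilon$. Consider the triples $(U,U',t)$ for which $(U,t)$ and $(U',t)$ give the same values of $\mathcal C_X$ and $W$. Their number is
$$\approx\frac{N(U,t)^2}{N(W,\mathcal C_X,t)}\ga\frac{N(\mathcal C_X)\,N(U\mid\mathcal C_X)^2}{N(W\mid\mathcal C_X,t)}\cdot\frac\sigma\epsilon .$$
By \eqref{twoends}, for most of them the two values of $\Phi^{(j)}(t)$ differ by at least $X^{1-\gamma}\epsilon\sigma^{-j}$. This difference varies by only $\la\epsilon\sigma^{-j}$ over $J$. Given such $U$ and $U'$, equality of the values of $W$ thus confines $t$ to an interval of length $\la\sigma X^{\gamma-1/j}$. So the number of triples is also $\la N(\mathcal C_X)N(U\mid\mathcal C_X)^2X^{\gamma-1/j}\sigma/\epsilon$. We conclude that
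$$N(W\mid\mathcal C_X,t)\ga X^{1/j-\gamma}.$$
If we insert this in \eqref{chain} and iterate $i$ times, we get
$$n(X)\ga X^{(1-j\gamma)(1-(1-1/j)^i)} .$$
For small $\gamma$ and large $i$ this contradicts \eqref{upper}.
\end{proof}

\section{Lengthening planks when the times are dense}

A \emph{configuration} of length $\ell$ is a set of pairs $(Z,I)$, with $Z\in\Z$ and $|I|=\ell$, together with an admissible plank $P=P(Z,I)$ over $I$ which contains $Z$. All the planks have the same dimensions $(\ell,w,h)$. We regard $I$ as part of the variable $P$. The \emph{density} of the configuration is
$$\Delta=\frac{\delta^2N(Z\mid P)}{wh}.$$
The main result of this section says that density is not lost when each geodesic is present for a dense set of times.

\begin{proposition}\label{dense}
Let $\ell\le\ell'\le\delta^{\varepsilon_0}$, and let $I'\supset I$ be the interval of length $\ell'$. Suppose that a configuration satisfies $N(I\mid Z,I')\approx\ell'/\ell$. Then for every $c>0$ there is a configuration of length $\ell'$, on a refinement of the pairs $(Z,I')$, with
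$$\Delta'\ge\delta^c\Delta,\qquad h'\ga h,\qquad w'/\ell'\la w/\ell .$$
\end{proposition}

We need two lemmas, neither of which requires the times to be dense. Fix a small $\kappa>0$.

\begin{lemma}\label{maximal}
Any configuration can be refined, and its planks replaced, so that the following holds. Up to $\approx$, the quantities $h$, $1/w$ and $\Delta(h/w)^\kappa$ do not decrease. Slopes change by $\la$ the new aspect. Moreover, for $1\le L\le w/h$:

{\rm(a)} each $L$-thickening of a plank contains $\la L^{1-\kappa}$ planks of the configuration;

{\rm(b)} each $L$-narrowing of $P$, about any of its geodesics, contains $\la L^{-1-\kappa}N(Z\mid P)$ of the geodesics assigned to $P$;

{\rm(c)} for each pair $(Z,I)$, the geodesic $Z$ lies in the $L$-thickenings of $\la L^{1-\kappa}$ planks over $I$.
\end{lemma}

\begin{proof}
Among all replacements obeying the conditions on $h$, $w$ and the slopes, choose one which maximizes the limiting exponent of $\Delta(h/w)^\kappa$. The maximum is attained, by a diagonal argument.

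Given $c>0$, successively remove $L$-thickenings which contain at least $\delta^{-c}L^{1-\kappa}$ of the remaining planks. If a proportion $\ga1$ were removed, these thickenings would form a configuration with a larger value of $\Delta(h/w)^\kappa$. So almost everything remains. Letting $c\to0$ slowly gives (a). The same argument with narrowings gives (b).

For (c), fix $P$. Let $P'$ be a plank whose $L$-thickening shares a geodesic with $P$. Let $\alpha$ be the angle between the slopes along this geodesic, and put $\Lambda=\max(L,\alpha w/h)$. Then $P'$ lies in the $\Lambda$-thickening of $P$, so by (a) there are $\la\Lambda^{1-\kappa}$ such $P'$ for each dyadic $\Lambda$. The shared geodesics lie in a $(\Lambda/L)$-narrowing of $P$. By (b), the average over the geodesics of $P$ of the number in (c) is therefore
$$\la\sum_{\Lambda\ge L}\Lambda^{1-\kappa}(L/\Lambda)^{1+\kappa}\la L^{1-\kappa}.$$
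Chebyshev's inequality and one more refinement finish the proof.
\end{proof}

\begin{lemma}\label{lengthen}
Let a configuration be as in Lemma \ref{maximal}, let $K$ be a small power of $1/\delta$, and let $I'\supset I$ have length $K\ell$. After a refinement there are a number $1\le\Lambda\le w/h$ and a configuration of planks $Q(Z,I')$ with dimensions
$$(K\ell,Kw,H),\qquad H=\min(K^C\Lambda h,Kw),$$
and density $\ga K^{-C}\Delta$. The plank $P(Z,I)$ determines $Q(Z,I')$, and $Q(Z,I')$ is equivalent to the plank of these dimensions with the center and frame of $P$.
\end{lemma}

\begin{proof}
Consider triples $(Z,I,\tilde I)$ with $I,\tilde I\subset I'$, and put $\tilde P=P(Z,\tilde I)$. By pigeonholing, the angle between the slopes of $P$ and $\tilde P$ along $Z$ is $\approx\Lambda h/w$, or at most $h/w$ if $\Lambda=1$. Since this holds for a proportion $\ga1$ of the triples, we can refine so that both slopes are within $\la\Lambda h/w$ of a single direction depending on $(Z,I')$. Take the plank centered at $Z$ with this slope and the stated dimensions, and let $Q$ be an equivalent member of a net. By Lemma \ref{planks}, each of $P$ and $\tilde P$ determines $Q$, and the last assertion holds.

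Lengthen $P$ and $\tilde P$ as in Lemma \ref{planks}(b). We see that their common geodesics lie in a $(K^{-C}\Lambda)$-narrowing of $P$. By Lemma \ref{maximal}(b), $N(Z\mid P,\tilde P)\la K^C\Lambda^{-1}N(Z\mid P)$, and so $N(\tilde P\mid P)\ga K^{-C}\Lambda$. Since $N(\tilde P\mid Z,Q)\le K$,
$$K\,N(Z\mid Q)\ga N(\tilde P\mid Q)\,N(Z\mid\tilde P)\ga K^{-C}\Lambda\,N(Z\mid P).$$
This gives the density bound.
\end{proof}

In the situation of Lemma \ref{lengthen}, put
\begin{equation}\label{eps}
\epsilon=h/H\le1/K,\qquad \mu=K\epsilon\,N(Z\mid P).
\end{equation}
By Lemma \ref{planks}(a), in the normalized coordinates of $Q$ the geodesics assigned to $P$ meet $\la(K\epsilon)^{-2}$ cubes of side $\epsilon$ over $I$. Each of these geodesics meets $\approx(K\epsilon)^{-1}$ cubes. So the average multiplicity is $\ga\mu$.

\begin{proof}[Proof of Proposition \ref{dense}]
We choose a large $b$, then a small $\kappa$, and then $K=\delta^{-\eta}$ with $\eta$ very small. We pass from $\ell$ to $\ell'$ in at most $1/\eta$ steps. In each step we apply Lemma \ref{maximal} and then Lemma \ref{lengthen}. After a refinement, one of three cases holds.

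\emph{Twisted steps:} $\Lambda\ge K^b$. We take $Q$ as the new configuration. We lose $K^C$ in density, and the aspect grows by a factor $\ga K^b$.

\emph{Curved steps:} $\Lambda<K^b$ and $\rr(Q)>\epsilon^2$ for all $Q$. Again we take $Q$ and lose $K^C$.

\emph{Flat steps:} $\Lambda<K^b$ and $\rr(Q)\le\epsilon^2$ for all $Q$. Here $\epsilon\ge K^{-C-b}$. By \eqref{geod}, the geodesics of $Q$ are straight to within $\epsilon$ in normalized coordinates. The times are dense and the multiplicity is $\ga\mu$. So Theorem \ref{WZthm} gives a convex set $U$ containing $\ga\mu|U|\epsilon^{-2}$ of the corresponding $\epsilon$-tubes. We remove these and repeat until half of the geodesics of $Q$ have been removed.

Let $U_0$ be the middle cross section of $U$. The differences between the lines in $U$ take values in $2(U_0-U_0)$. This is a symmetric convex set of area $O(|U|)$ which contains an $\epsilon$-disc. In the original Fermi coordinates it is comparable to a rectangle with sides $w'\ge h'$, where
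$$w'h'\la|U|KwH,\qquad h\la h'\la H,\qquad \epsilon Kw\la w'\la Kw .$$
Its long side makes an angle $\la H/w'$ with the $x_1$-axis. By Lemma \ref{planks}(a), the geodesics removed with $U$ lie in a plank of dimensions $(K\ell,w',h')$. By \eqref{rho} this plank is admissible, since its value of $\rr$ is $\la\rr(Q)/\epsilon$ plus a negligible error. We pigeonhole $w'$ and $h'$. The new density is $\ga\delta^2\mu/(\epsilon^2KwH)=\Delta$, so flat steps lose nothing.

In every step, up to $\approx$, neither $h$ nor $\ell/w$ decreases, and so the aspect decreases by at most a factor $K$. The aspect lies between $\delta$ and $1$. Hence the product of all its increases is $\la\delta^{-2}$. It follows that Lemma \ref{maximal} costs at most $\delta^{2\kappa}$ in all, and that the twisted steps cost at most $\delta^{C/b}$. By the next lemma the set of curved steps is porous, with a constant independent of $\eta$. Their number is thus $o(1/\eta)$ as $\eta\to0$, and their total cost is an arbitrarily small power of $\delta$.
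\end{proof}

\begin{lemma}\label{porous}
There are $\vartheta,c>0$ and $n_0$, independent of $\eta$, with the following property. If $n_0\le n\le c/\eta$, then any $n$ consecutive steps contain $\vartheta n$ consecutive steps none of which is curved.
\end{lemma}

\begin{proof}
Suppose that some block of $n$ steps has no such gap, and put $R_0=K^n$. We take $c$ so small that all errors below are negligible. We take $n_0$ so large that $K^b\le R_0^\vartheta$. In this proof only, $\la$ and $\approx$ also allow factors $R_0^{C\vartheta}$.

Consider the configuration given by Lemma \ref{maximal} at the first curved step of the block. Let its planks $P$ have dimensions $(\ell,w,h)$, and put $r=h/(w\ell^2)$. We keep only the pairs $(Z,I)$ which survive all the refinements in the block. Their times are still dense. Let $\phi(Z,I)$ be the slope of $P(Z,I)$ along $Z$, measured in a parallel frame.

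\emph{Step 1. Curvature along typical geodesics.} At a curved step with dimensions $(\ell_i,w_i,h_i)$, the planks have $\rr\approx1$, by Lemma \ref{lengthen} and polynomial growth. In particular $w_i/h_i\ga\ell_i^{-2}$.

For such a plank we shall use the following fact. Let $F(\tau,y_0,p)$ be a polynomial of bounded degree, where $(y_0,p)$ stands for the initial value of $(y,\dot y)$. Suppose that $|F|\le1$ for the geodesics in a refinement of the plank, each at a dense set of times. Then $|F|\la1$ on the unit cube. Indeed, by the Remez inequality in $\tau$, the coefficients of $F$ as a polynomial in $\tau$ are $\la1$ at these points $(y_0,p)$. If one coefficient had much larger norm, these points would lie in a semialgebraic set of bounded complexity and polynomially small area. Such a set is covered by $O(L)$ discs of radius $1/L$, for a small power $L$ of $1/\delta$ (see \cite{YC}). By Lemma \ref{maximal}(b), these discs contain only a proportion $O(\delta^{-o(1)}L^{-\kappa})$ of the geodesics, which is a contradiction.

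We apply this to multiples of $\rho$. After a refinement, at each curved step and at a dense set of the surviving times,
\begin{equation}\label{typical}
|\Ric(e_i,n_i)|\approx h_i/(w_i\ell_i^2),
\end{equation}
where $e_i$ is the slope along $Z$ at that step.

\emph{Step 2. The slopes.} A step rotates slopes by $\la$ the larger of the aspects before and after it. The aspect at any step is $\la$ the aspect at the next curved step, since it decreases by at most $K$ per step.

Let $a_i$ be the largest aspect at the curved steps of the block up to the $i$-th step. Then $e_i$ is within $\la a_i$ of $\phi(Z,I)$. In the direction $\phi(Z,I)$ we have $|\Ric|\la r$, by admissibility. So \eqref{typical}, at the step where the maximum is attained, gives $a_i\la\ell_i^2(r+a_i)$. Hence $a_i\la r\ell_i^2$.

Thus $\phi(Z,\cdot)$ varies by $\la r\ell_i^2$ on each interval used at a curved step. We discard the times very near the endpoints of these intervals. Since consecutive curved lengths $\ell_i$ are $\approx$ each other, we obtain
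\begin{equation}\label{modulus}
|\phi(Z,I)-\phi(Z,\tilde I)|\la rd^2
\end{equation}
whenever $I$ and $\tilde I$ start a distance $d\le R_0^{2/3}\ell$ apart.

\emph{Step 3. Long planks.} Let $R$ be a fixed positive power of $R_0$ with $R\le R_0^{1/3}$. Center $P$ at one of its geodesics $Z$, and consider $\rho(\tau,y_0+p\tau,p)$ for $\tau$ in an interval of length $R^2$. At a surviving geodesic of $P$ and one of its surviving times, this polynomial is $\la1$. This follows from \eqref{rho}, \eqref{modulus} and the admissibility of the plank of that geodesic at that time. By Step 1 it is then $\la1$ throughout this interval, for $|y_0|,|p|\le1$.

We draw two conclusions. The plank centered at $Z$ with slope $\phi(Z,I)$ and dimensions $(R\ell,w,R^2h)$ is admissible. Also, $\rho(\tau,0,0)$ varies by $\la1/R$ over its length, and is $\approx1$ by \eqref{typical}.

Now let $G$ be the plank with the same center and slope and dimensions $(R\ell,w/R,Rh)$. By \eqref{modulus} we may take $G$ to depend only on $Z$ and the long interval, and we replace it by an equivalent member of a net. Put $\epsilon=1/R$. Since $A$ and $B$ vanish at $y=0$, in the normalized coordinates of $G$ we have
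$$\|B\|\la\epsilon,\qquad |\ddot z-\rho_0y|\la\epsilon,$$
where $\rho_0$ is a constant with $|\rho_0|\approx1$. So, with errors $\la\epsilon$, each geodesic of $G$ is given by $z=\Pi$ and $\rho_0y=\Pi''$ for a cubic polynomial $\Pi$.

\emph{Step 4. Use of Proposition \ref{cubic}.} By Lemma \ref{planks}(a), recentering $G$ at one of its geodesics is a translation up to errors $\la\epsilon$. In the coordinates of $G$, the interval $I$ has length $\approx\epsilon$. Let it start at time $t$, and let $\rho_0q$ be the normalized slope $\phi(Z,I)$. Then $P(Z,I)$ meets the box of $G$ in the slab
$$|z-\rho_0qy-u|\la\epsilon,\qquad u=\Pi(t)-q\Pi''(t).$$
Hence $P$ and $G$ determine the variable $S$ of Proposition \ref{cubic}, with $\omega=Z$. Moreover, suppose that a geodesic of $G$ satisfies the inequality in (iii) for a value of $S$ coming from a plank $P'$. Then it lies in the $L$-thickening of $P'$. So (iii) follows from Lemma \ref{maximal}(c). Hypothesis (ii) is \eqref{modulus}, and (i) is the density of the times. If $\vartheta$ is small enough we conclude that
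\begin{equation}\label{few}
N(\rd\Pi\epsilon\mid P,G)\la R^{1/10}.
\end{equation}

In the coordinates of $P$, at the start of $I$, put $Y(R)=(\rd y{R^{-2}},\rd{\dot y}{R^{-3}})$. Then $P$, $G$ and $\rd\Pi\epsilon$ determine $Y(R)$. Also $P$ and $Y(R^{2/3})$ determine $G$. Indeed, if two geodesics share these data and we center $G$ at one of them, then the other has normalized initial data $\la1$ and essentially the same slope. So \eqref{few} gives
$$N(Y(R)\mid P)\la R^{1/10}N(Y(R^{2/3})\mid P).$$
We apply this three times, starting from $R=R_0^{1/3}$, and then use the trivial bound $N(Y(R')\mid P)\la R'^5$. The result is
$$N(Y(R)\mid P)\la R^{3/10+40/27}.$$
But Lemma \ref{maximal}(b) gives $N(Y(R)\mid P)\ga R^2$. Since $3/10+40/27<2$, this is a contradiction for small $\vartheta$.
\end{proof}

\section{Bounds for the maximal function}

To handle sparse sets of times we first need an estimate for polynomial curves. We get it by lifting them to lines in a higher dimension, an idea due to Nadjimzadah \cite{N2}.

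\begin{lemma}\label{lift}
Let $\epsilon$ be a positive power of $\delta$. Let $\mathcal T$ be a set of curves $\tau\mapsto(\tau,y(\tau),z(\tau))$ with $\deg y\le1$, $\deg z\le k-1$ and coefficients $\la1$. Assume that they pass through distinct $\epsilon$-squares at time $\tau_0$. Suppose that each meets a set $\E'$ of $\epsilon$-cubes for a set of times which has measure $\ga\nu$ and lies at distance $\approx1$ from $\tau_0$. Then $\#\E'\ga\nu^{k+1}\epsilon^{-1}\#\mathcal T$.
\end{lemma}

\begin{proof}
Put $s=\tau-\tau_0$. For each curve, and for each $(a_1,\dots,a_{k-2})$ in an $\epsilon$-grid of the unit cube, there are unique affine functions $\zeta_0,\dots,\zeta_{k-2}$ with
$$z=\sum_{i=0}^{k-2}s^i\zeta_i(s),\qquad \zeta_0(0)=z(\tau_0),\qquad\zeta_i(0)=a_i\quad(i\ge1).$$
This gives $\approx\epsilon^{2-k}\#\mathcal T$ lines $(s,y,\zeta)$ in $\mathbb R^{k+1}$, passing through distinct $\epsilon$-cubes at $s=0$. The preimage of $\E'$ under $(s,y,\zeta)\mapsto(s,y,\sum s^i\zeta_i)$ has $\la\epsilon^{2-k}\#\E'$ cubes in the relevant region. The projective map $(s,x)\mapsto(1/s,x/s)$ is bi-Lipschitz with constant $\la1$ where $|s|\approx1$, and it turns positions at $s=0$ into directions. Now apply Theorem \ref{Kthm} with $n=k+1$.
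\end{proof}

\begin{proposition}\label{sparse}
In Lemma \ref{lengthen}, suppose that $\Lambda<K^b$, where $K^b$ is a sufficiently small power of $1/\delta$. Put $\nu=N(I\mid Z,I')/K$. Then for every $c>0$ there is a configuration of length $K\ell$, on a refinement of the pairs $(Z,I')$, with
$$\Delta'\ge\delta^c\nu^k\Delta,\qquad h'\ga h,\qquad w'\la Kw .$$
\end{proposition}

\begin{proof}
We work in the Fermi coordinates of $Q$, with $\epsilon$ and $\mu$ as in \eqref{eps}. Put $\theta=w/\ell$. Along a geodesic of $Q$, all derivatives of $x_2(s)$ are $\la\theta$. The $k$-th derivative at $s=0$ is a smooth function of the initial data which vanishes at the center. It therefore equals a constant multiple of $x_1'(0)$, with an error $\la Kw+H/(K\ell)+\theta^2$.

By Lemma \ref{planks}(d), $H\ga\theta(K\ell)^k$. So Taylor's theorem shows that, for some constant $|c_Q|\la1$, the function $z-c_Q\tau^{k-1}y$ is a polynomial of degree at most $k-1$ up to a negligible error. Likewise $y$ is affine. This shear distorts $\epsilon$-cubes by a factor $\la1$, so Lemma \ref{lift} applies to the geodesics of $Q$.

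Divide $I'$ into intervals of length $\epsilon K\ell$, and let $\tau_0$ range over their starting times. For all but a small proportion of the pairs $(Z,\tau_0)$, at least half of the intervals $I$ of $Z$ are at normalized distance $\ga1$ from $\tau_0$. We refine these pairs so that each occupied $\epsilon$-square at time $\tau_0$ contains $\approx\mu'$ geodesics of $Q$.

Fix a typical $Q$ and $\tau_0$, and choose one geodesic from each occupied square. Let $\E'$ be the set of cubes met by the geodesics of $Q$ over their intervals $I$. By the remark after \eqref{eps},
$$\#\E'\la N(P\mid Q)(K\epsilon)^{-2}\approx\frac{\nu\,N(Z\mid Q)}{\epsilon\mu}.$$
On the other hand, Lemma \ref{lift} gives $\#\E'\ga\nu^{k+1}\epsilon^{-1}N(Z\mid Q)/\mu'$. Hence $\mu'\ga\nu^k\mu$.

The geodesics through one square stay within $\la\epsilon$ of each other for a normalized time $\epsilon$. So they lie in an admissible plank of dimensions $(\epsilon K\ell,\epsilon Kw,h)$. These planks form a configuration of density
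$$\approx\frac{\delta^2\mu'}{\epsilon Kwh}\ga\nu^k\Delta,$$
and its times are dense in $I'$. Proposition \ref{dense} now finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{discrete}]
We start at length $\ell_0=\delta^{1-\varepsilon_0}$, with $w=h=\delta$. The geodesics passing near a given cube lie in a single plank of these dimensions. For each $Z$, and each interval $I$ over which $Z$ passes near $\E$, we choose one such cube. This gives a configuration with
\begin{equation}\label{start}
\Delta_0\ga\delta^{\varepsilon_0}\frac{\lambda\delta^{-1}\#\Z}{\#\E},\qquad N(I\mid Z)\ga\lambda/\ell_0 .
\end{equation}

We lengthen it to $\ell=\delta^{\varepsilon_0}$ in steps of ratio $K=\delta^{-\eta}$. In each step we apply Lemmas \ref{maximal} and \ref{lengthen}. If $\Lambda\ge K^b$ we pass to $Q$, and otherwise we use Proposition \ref{sparse}. As before, the aspect decreases by at most $K$ per step. So the steps with $\Lambda\ge K^b$ cost at most $\delta^{C/b}$, and Lemma \ref{maximal} costs at most $\delta^{2\kappa}$. By \eqref{start}, the product of the numbers $\nu$ over all steps is $\ga\lambda$. We take $b$ large, $\kappa$ small, then $\eta$ small, and finally $c$ much smaller than $\eta$. The final configuration then has
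$$\Delta\ge\delta^{\varepsilon_0}\lambda^k\Delta_0 .$$

The geodesics in a final plank cross $t=t_0$ in a disc of radius $\la w/\ell$. They are $\delta$-separated there, so $N(Z\mid P)\la(w/\ell\delta)^2$. By Lemma \ref{planks}(d),
$$\Delta\la\frac{w}{\ell^2h}\la\ell^{-m-4}=\delta^{-(m+4)\varepsilon_0}.$$
Together with \eqref{start}, this gives $\#\E\ga\delta^{O(\varepsilon_0)}\lambda^{k+1}\delta^{-1}\#\Z$. Since $\varepsilon_0$ is arbitrary, there can be no sequence of counterexamples to the proposition.
\end{proof}

This completes the proof of \eqref{mainest}. Corollary \ref{dim} follows by the usual argument \cite{B}. Given a cover of $\Omega$ by small balls, pigeonholing gives a radius $\delta=2^{-j}$ at which Proposition \ref{discrete} applies with $\lambda\ge cj^{-2}$ and $\#\Z\ge cj^{-2}\delta^{-2}$. So the cover has at least $c_\varepsilon\delta^{-3+\varepsilon}$ balls of this radius. Here $\lambda\ga1$, so Proposition \ref{dense} can be applied directly to \eqref{start}, and Theorem \ref{Kthm} is not needed.

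\section{Negative results and some problems}

We now prove the second half of Theorem \ref{main}. The construction follows the examples in \cite{MS,S}. Suppose that $\Ric(E,N)=cs^m+O(s^{m+1})$ along $\gamma$, with $c\ne0$. Let $J_1,J_2$ be the Jacobi fields with
$$J_1(0)=E,\quad J_1'(0)=0,\qquad J_2(0)=0,\quad J_2'(0)=E .$$
By the Jacobi equation, their $N$ components have leading terms
$$-\frac{cs^{m+2}}{(m+1)(m+2)}\qquad\text{and}\qquad-\frac{cs^{m+3}}{(m+2)(m+3)} .$$
So $J_1\wedge J_2$ vanishes to order exactly $k$ at $s=0$.

Consider the geodesics with the initial data of $a_1J_1+a_2J_2$, where $|a_i|\le\delta^{1/2}$. In Fermi coordinates they agree with these fields up to $O(\delta)$. Near a point where $J_1\wedge J_2\ne0$ they fill a set of measure at least $c\delta$.

Put $\ell=\delta^{1/2k}$. For $|s|\le\ell$ these geodesics lie within $O(\delta)$ of the strip swept out by the vectors $aJ_1(s)$ with $|a|\le C\delta^{1/2}$. Let $f$ be the characteristic function of a $C\delta$-neighborhood of this strip. Then $\|f\|_p^p\le C\ell\delta^{3/2}$, while $f^*_\delta\ge c\ell$ on a set of measure $c\delta$. Consequently
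$$\|f^*_\delta\|_p^p\big/\|f\|_p^p\ge c\,\ell^{p-1}\delta^{-1/2}=c\,\delta^{-(k+1-p)/2k}.$$
This rules out \eqref{mainest} when $p<k+1=m+4$.

Our arguments do not determine the exact growth of the norm for all $p<m+4$. The examples in \cite{S} suggest that it depends on nonlinear terms in the geodesic equation as well as on $m$. We also have no corresponding result in dimensions four and higher. The first obstacle there is that Theorem \ref{WZthm} is false as stated, because lines can concentrate near quadrics, so the flat steps would have to allow curved boxes. Finally, it would be interesting to know whether Proposition \ref{cubic} has an oscillatory analogue which gives sharp Bochner--Riesz bounds on three-manifolds of finite order.

\begin{thebibliography}{GGNSZ}

\bibitem[B]{B} J. Bourgain, \emph{Besicovitch type maximal operators and applications to Fourier analysis}, Geom. Funct. Anal. 1 (1991), 147--187.

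\bibitem[DGG]{DGG} S. Dai, L. Gong and S. Guo, \emph{The (local) geometry of oscillatory integrals on manifolds: dimension three}, arXiv:2606.12927.

\bibitem[DGGZ]{DGGZ} S. Dai, L. Gong, S. Guo and R. Zhang, \emph{Oscillatory integral operators on manifolds and related Kakeya and Nikodym problems}, Camb. J. Math. 12 (2024).

\bibitem[GGW]{GGW} S. Gan, S. Guo and H. Wang, \emph{A restricted projection problem for fractal sets in $\mathbb R^n$}, arXiv:2211.09508.

\bibitem[GaLX]{GaLX} C. Gao, D. Liu and Y. Xi, \emph{Curved Kakeya sets and Nikodym problems on manifolds}, arXiv:2503.11574.

\bibitem[GGNSZ]{GGNSZ} S. Guo, L. Guth, A. Nadjimzadah, M. Shen and R. Zhang, \emph{Curved Kakeya problems and the projective geometry of paths}, arXiv:2607.27629.

\bibitem[GLYZ]{GLYZ} S. Guo, Z. K. Li, P.-L. Yung and P. Zorin-Kranich, \emph{A short proof of $\ell^2$ decoupling for the moment curve}, Amer. J. Math. 143 (2021).

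\bibitem[GuLX]{GuLX} S. Guo, D. Liu and Y. Xi, \emph{Curved Kakeya sets for generic phases in odd dimensions}, arXiv:2508.17706.

\bibitem[GWZ]{GWZ} L. Guth, H. Wang and J. Zahl, \emph{A streamlined proof of the Kakeya set conjecture in $\mathbb R^3$}, arXiv:2601.14411.

\bibitem[MS]{MS} W. Minicozzi and C. D. Sogge, \emph{Negative results for Nikodym maximal functions and related oscillatory integrals in curved space}, Math. Res. Lett. 4 (1997), 221--237.

\bibitem[N1]{N1} A. Nadjimzadah, \emph{New curved Kakeya estimates}, arXiv:2503.15760.

\bibitem[N2]{N2} A. Nadjimzadah, \emph{Lifting curved Kakeya sets to linear Kakeya sets}, arXiv:2609.06299.

\bibitem[O]{O} OpenAI, \emph{Local smoothing for the Euclidean wave equation}, preprint, October 25, 2026, github.com/openai/math.

\bibitem[S]{S} C. D. Sogge, \emph{Concerning Nikodym-type sets in 3-dimensional curved spaces}, J. Amer. Math. Soc. 12 (1999), 1--31.

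\bibitem[T]{T} T. Tao, \emph{The Bochner--Riesz conjecture implies the restriction conjecture}, Duke Math. J. 96 (1999), 363--375.

\bibitem[WZ]{WZ} H. Wang and J. Zahl, \emph{Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions}, arXiv:2502.17655.

\bibitem[Wa]{Wa} X. Wang, \emph{OpenAI's proof of the local smoothing conjecture: a harmonic analytic perspective}, arXiv:2611.30274.

\bibitem[W]{W} T. Wolff, \emph{A Kakeya-type problem for circles}, Amer. J. Math. 119 (1997), 985--1026.

\bibitem[YC]{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
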